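\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Uniqueness of the nematic equilibrium in Onsager's hard-rod model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the set of global minimisers of Onsager's free energy for hard rods in three dimensions, with the exact excluded-volume kernel $|p\times q|$, at every concentration. It will be shown that there is a single critical concentration. Below it the isotropic state is the only minimiser. Above it the minimiser is unique up to rotation, is prolate uniaxial, and depends analytically on the concentration. At the critical value these two states are the only minimisers, and the order parameter jumps. A description of this kind was previously available for the Maier-Saupe approximation of the kernel. The proof passes to a dual problem for the moments of the orientation distribution, and then shows that one scalar moment controls all the others. If this moment lies below an explicit threshold, a prolate critical point has more energy than the isotropic state. If it lies above the threshold, a commutator identity shows that the critical point is strictly stable among uniaxial states, and uniqueness follows from an index argument.
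\end{abstract}

\section{Introduction}
In Onsager's theory of the isotropic-nematic transition \cite{onsager}, a spatially homogeneous suspension of long hard rods is described by a probability density $f$ for the direction of a rod. At dimensionless concentration $\rho>0$, its equilibria are the minimisers of
\begin{equation}\label{eqEnergy}
\mf(f,\rho)=\int_{\Sp}f(p)\ln f(p)\,dp+\frac{\rho}{2}\int_{\Sp}\int_{\Sp}|p\times q|\,f(p)f(q)\,dq\,dp,
\end{equation}
where $dp$ is the uniform probability measure on the sphere. Onsager analysed \eqref{eqEnergy} with a family of trial functions, and Kayser and Ravech\'e \cite{kayser} later computed axially symmetric solutions of the Euler-Lagrange equation. Such calculations show a single nematic minimiser, which appears discontinuously and persists to all higher concentrations, and it is customary to speak of {\it the} nematic state of the model. However, $\mf$ is not convex, and the calculations do not prove that there is no second nematic minimiser, or no transition from one nematic state to another.

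If the kernel is replaced by the Maier-Saupe kernel $1-(p\cdot q)^2$ the problem becomes finite dimensional. All its critical points were classified by Fatkullin and Slastikov \cite{fatkullin} and by Liu, Zhang and Zhang \cite{liu}; see \cite{guan} for stability in higher dimensions. Much less is known for the exact kernel. Vollmer \cite{vollmer} found the bifurcation points of the isotropic state, showed that the first, at $\rho=\frac{32}{\pi}$, is transcritical and uniaxial, and proved uniqueness of the isotropic state at small concentration. These results do not reach the nematic minimiser, which is not close to the isotropic state. Ball \cite{ball} proved that critical points are smooth and that some are not axially symmetric, and left open the symmetry of minimisers. Further non-symmetric critical points were found numerically in \cite{yin}. More recently Mun and Rosenzweig \cite{mun1,mun2} have studied how the uniform state loses global minimality, for the planar version of the model and for some other kernels on spheres.

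The aim of this paper is to prove uniqueness for \eqref{eqEnergy} with no restriction on the concentration. The main result, Theorem \ref{theoremMain}, gives a number $\rho_c$ and an analytic family of increasing functions $f_\rho:[0,1]\to(0,\infty)$, $\rho\geq\rho_c$, such that the global minimisers of $\mf(\cdot,\rho)$ are precisely
\begin{equation}
f\equiv1\quad\text{if }\rho\leq\rho_c,\qquad\qquad p\mapsto f_\rho\big((p\cdot n)^2\big),\ n\in\Sp,\quad\text{if }\rho\geq\rho_c.
\end{equation}
The reduction to moments resembles the method used by Taylor \cite{taylor} for a model of dense nematics. There the non-convex part of the energy depends on $f$ only through certain moments. Once these are fixed, what remains is a convex entropy problem that can be treated by duality \cite{borwein}, and the analysis can be carried out on the moments alone. In \cite{taylor} the moments are the five components of the Q-tensor, whereas here there are infinitely many. We will show that for a minimiser they are non-negative in a suitable basis, and that one of them controls the rest.

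The paper is organised as follows. In Section \ref{secProlate} the dual problem is used to show that minimisers are isotropic or prolate uniaxial (Proposition \ref{propProlate}). The device of replacing coefficients by their moduli goes back to the majorant inequality of Hardy and Littlewood, and related positivity arguments appear in \cite{ginibre,lenzmann}. In Section \ref{secMoments} we show that the logarithm of a prolate critical point is, up to a constant, a power series $u$ in $s=(p\cdot n)^2$ with non-negative coefficients, and that the Euler-Lagrange equation is an order-preserving fixed point problem for these coefficients. The controlling moment is the first coefficient, $d_0=u'(0)$. Section \ref{secWeak} shows that a prolate critical point with $d_0\leq\frac{11}{4}$ has more energy than the isotropic state (Proposition \ref{propWeak}). Section \ref{secStrong} shows that there is at most one with $d_0\geq\frac{11}{4}$ (Proposition \ref{propUnique}), using the fixed point index as in \cite{amann}. Both sections make use of the sign-change arguments familiar from total positivity \cite{karlin}. The phase diagram is deduced in Section \ref{secPhase}. The proofs require the values of a few explicit sums, which are tabulated in the appendix.

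\section{The dual problem and prolate symmetry}\label{secProlate}

\begin{definition}[Notation and energy]
Let $\mathcal{P}(\Sp)=\{f\in L^1(\Sp):f\geq0,\ \int_{\Sp}f\,dp=1\}$, and define $\mf$ on $\mathcal{P}(\Sp)$ by \eqref{eqEnergy}. The dependence on $\rho$ will usually be omitted, and a minimiser always means a global minimiser. A {\it critical point} is a positive continuous $f\in\mathcal{P}(\Sp)$ such that
\begin{equation}\label{eqEL}
\ln f(p)+\rho\int_{\Sp}|p\times q|f(q)\,dq\quad\text{is independent of }p.
\end{equation}
The {\it isotropic state} is $f\equiv1$. A density is {\it prolate} if it is a non-constant, non-decreasing function of $(p\cdot n)^2$ for some $n\in\Sp$.
\end{definition}

Minimisers exist and are critical points, and every critical point belongs to $C^\infty(\Sp)$ \cite[Section 2]{ball}.

Write $1-\sqrt{1-t^2}=\sum_{l\geq1}\kappa_lt^{2l}$, so that $\kappa_l>0$ and $\sum\kappa_l=1$. Given an orthonormal frame $(e_1,e_2,e)$, let $\zeta=\frac{1}{\sqrt2}(p\cdot e_1+ip\cdot e_2)$. For each triple $\nu=(a,b,c)$ of non-negative integers with $a+b+c=2l$, $l\geq1$, define
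\begin{equation}
\varphi_\nu(p)=\left(\frac{\kappa_l(2l)!}{a!\,b!\,c!}\right)^{1/2}\zeta^a\,\overline{\zeta}^{\,b}(p\cdot e)^c,\qquad \xi_\nu(f)=\int_{\Sp}\overline{\varphi_\nu}f\,dp.
\end{equation}
By the multinomial theorem $1-|p\times q|=\sum_\nu\varphi_\nu(p)\overline{\varphi_\nu(q)}$, and in particular $\sum_\nu|\varphi_\nu|^2=1$. The interaction energy is therefore $\frac{\rho}{2}(1-|\xi(f)|^2)$. We call $\xi\in\ell^2$ admissible if $\xi_{(b,a,c)}=\overline{\xi_{(a,b,c)}}$ for all triples. For such $\xi$ let $f_\xi\in\mathcal{P}(\Sp)$ be proportional to $\exp(\rho\sum\xi_\nu\varphi_\nu)$, and define the dual function
\begin{equation}
J(\xi)=\frac{\rho}{2}|\xi|^2-\ln\int_{\Sp}\exp\Big(\rho\sum_\nu\xi_\nu\varphi_\nu\Big)\,dp.
\end{equation}

\begin{lemma}\label{lemmaDual}
If $f$ is a minimiser of $\mf$, then $\xi(f)$ is a minimiser of $J$ and $f=f_{\xi(f)}$.
\end{lemma}
\begin{proof}
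For any $g\in\mathcal{P}(\Sp)$ and admissible $\xi$, expanding the square gives
\begin{equation}
\mf(g)-\frac{\rho}{2}+\frac{\rho}{2}|\xi-\xi(g)|^2=J(\xi)+\int_{\Sp}g\ln\frac{g}{f_\xi}\,dp.
\end{equation}
Hence $J(\xi)\geq\mf(f_\xi)-\frac\rho2\geq\mf(f)-\frac\rho2=J(\xi(f))+\int f\ln(f/f_{\xi(f)})$. The last integral is non-negative, and choosing $\xi=\xi(f)$ shows that it vanishes.
\end{proof}

\begin{lemma}\label{lemmaPhase}
Let $f$ be a minimiser. Then every $e\in\Sp$ can be completed to an orthonormal frame $(e_1,e_2,e)$ in which $\xi_\nu(f)\geq0$ for all $\nu$.
\end{lemma}
\begin{proof}
Take any frame containing $e$, write $\xi=\xi(f)$, and let $m(\nu)=a-b$. We have the absolutely convergent expansion
\begin{equation}
\int_{\Sp}\exp\Big(\rho\sum_\nu\xi_\nu\varphi_\nu\Big)\,dp=\sum_{k\geq0}\frac{\rho^k}{k!}\sum_{\nu_1,\dots,\nu_k}\xi_{\nu_1}\cdots\xi_{\nu_k}\int_{\Sp}\varphi_{\nu_1}\cdots\varphi_{\nu_k}\,dp.
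\end{equation}
The last integral vanishes unless $\sum m(\nu_i)=0$. In that case it is positive, as the integrand is a positive multiple of a product of even powers of $|\zeta|$ and $p\cdot e$. The sequence $(|\xi_\nu|)$ is admissible and has the same norm as $\xi$. Since $\xi$ minimises $J$, it follows that $\xi_{\nu_1}\cdots\xi_{\nu_k}\geq0$ whenever $\sum m(\nu_i)=0$.

Exchanging $a$ and $b$ changes the sign of $m(\nu)$ and conjugates $\xi_\nu$. Therefore the sums $\sum m(\nu_i)$ with all $\xi_{\nu_i}\neq0$ form a subgroup of $\mathbb{Z}$, and $\sum m(\nu_i)\mapsto\prod\xi_{\nu_i}/|\xi_{\nu_i}|$ is a well-defined homomorphism from this subgroup to the unit circle. Any such homomorphism has the form $m\mapsto e^{im\phi}$. Thus $\xi_\nu=e^{im(\nu)\phi}|\xi_\nu|$ for all $\nu$, and a rotation of the frame about $e$ removes the phases.
\end{proof}

\begin{proposition}\label{propProlate}
Every minimiser is isotropic or prolate.
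\end{proposition}
\begin{proof}
Let $f$ be a non-constant minimiser. In a frame given by Lemma \ref{lemmaPhase} we have $\xi_{(a,b,c)}=\xi_{(b,a,c)}$, so that $f=f_{\xi(f)}$ is invariant under reflection in the plane spanned by $e$ and $e_1$. As $e$ is arbitrary, $f$ has infinitely many mirror planes. Its symmetry group is then an infinite closed subgroup of $\mathrm{O}(3)$, and so contains all rotations about some axis $n$. This axis is unique because $f$ is not constant, so each mirror plane either contains $n$ or is orthogonal to it.

Write $f=g(\theta)$, where $\theta$ is the angle from $n$. The function $g$ is smooth, even and $\pi$-periodic, since the $\varphi_\nu$ are even. Take $e$ at an angle $\epsilon\in(0,\frac\pi2)$ from $n$. Then the plane of $e$ and $e_1$ contains $n$. For $\theta\in[0,\frac\pi2]$ and $p_\pm=e\cos\theta\pm e_1\sin\theta$ we have $\varphi_\nu(p_+)=|\varphi_\nu(p_-)|$, so that $f(p_+)\geq f(p_-)$. Hence $g(\theta+\epsilon)-g(\theta-\epsilon)$ does not change sign for $\theta\in[0,\frac\pi2]$. Letting $\epsilon\to0$ along a sequence for which this sign is fixed shows that $g$ is monotone on $[0,\frac\pi2]$.

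Finally, the Q-tensor $\int(p\otimes p-\frac13I)f\,dp$ equals $S(n\otimes n-\frac13I)$ for some $S$, and $\xi_{(2,0,0)}\geq0$ reads $S\sin^2\epsilon\geq0$. A non-constant density that is non-increasing in $(p\cdot n)^2$ has $S<0$. Therefore $f$ is prolate.
\end{proof}

\section{The Euler-Lagrange equation for prolate states}\label{secMoments}

From now on the axis $n$ is fixed. We write $x=p\cdot n$ and $s=x^2$, and identify functions of $s\in[0,1]$ with functions on the sphere, so that $\int F=\int_0^1F(x^2)\,dx$.

\begin{definition}
For $u\in C[0,1]$ let $f_u=e^u/\int e^u$, and let $\av{\cdot}_u$ and $\Cov_u$ denote the mean and covariance with respect to $f_u$. Let $\mk F$ be the function of $s$ that vanishes at $s=0$ and differs from $-\frac4\pi\int_{\Sp}|p\times q|F(q)\,dq$ by a constant. Set
\begin{equation}
\lambda=\frac{\pi\rho}{4},\qquad T(u)=\lambda\mk f_u.
\end{equation}
If $u(0)=0$, then $f_u$ is a critical point precisely when $T(u)=u$. Let $X$ be the Banach space of real series $u=\sum_{k\geq1}u_ks^k$ with $\|u\|=\sum|u_k|<\infty$, and $\ma\subset X$ the cone on which all $u_k\geq0$. We write $u\succeq v$ if $u-v\in\ma$, and always denote the Taylor coefficients of $u'$ by $d_0,d_1,\dots$. Finally, for $k\geq0$ let
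\begin{equation}
\alpha_k=4^{-k}\binom{2k}{k},\qquad\beta_k=(2k+1)\alpha_k,\qquad\mu_k=\frac{\alpha_k}{2k+2},\qquad R_k(s)=\sum_{j\geq0}\alpha_j\beta_{k-1-j}s^j,
\end{equation}
with the convention that $\beta_k=0$ for $k<0$.
\end{definition}

The numbers $\alpha_k$ and $\beta_k$ are the Taylor coefficients of $(1-t)^{-1/2}$ and $(1-t)^{-3/2}$. We will use that $\beta_{k-1}=2k\alpha_k$, and Wallis' inequalities $\pi(k+\frac14)\leq\alpha_k^{-2}\leq\pi(k+\frac12)$. If $Y$ is a random variable with the $\mathrm{Beta}(\frac12,\frac32)$ distribution, the beta integral gives
\begin{equation}\label{eqBeta}
\mu_k=\tfrac12\mathbb{E}\,Y^k,\qquad R_k(s)=k\,\mathbb{E}(1-Y+Ys)^{k-1}.
\end{equation}
In particular, for each $s\in[0,1]$ the sequence $R_k(s)/k$, $k\geq1$, is positive and non-increasing, and $R_k(1)=k$.

\begin{lemma}\label{lemmaKernel}
We have $(\mk s^k)'=\mu_kR_k$ and $(\mk s^k)(1)=2\mu_k(\beta_k-1)\leq\frac{4}{\pi(2k+1)}$.
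\end{lemma}
\begin{proof}
In polar coordinates $(\gamma,\phi)$ about $p$ we have $q\cdot n=x\cos\gamma+\sqrt{1-s}\sin\gamma\cos\phi$. Averaging over $\phi$ and evaluating the beta integrals,
\begin{equation}
\begin{split}
\int_{\Sp}|p\times q|(q\cdot n)^{2k}\,dq=&\sum_{i=0}^k\binom{2k}{2i}\alpha_is^{k-i}(1-s)^i\int_0^1t^{2k-2i}(1-t^2)^{i+\frac12}\,dt\\
=&\frac{\pi\mu_k}{2}\sum_{i=0}^k\binom ki\beta_is^{k-i}(1-s)^i.
\end{split}
\end{equation}
The last sum is the coefficient of $t^k$ in $(1-ts)^{1/2}(1-t)^{-3/2}$. Its derivative is therefore $-\frac12R_k$, and it equals $\beta_k$ at $s=0$ and $1$ at $s=1$. The bound follows from $2(2k+1)\mu_k\beta_k=4(k+1)\alpha_{k+1}^2\leq\frac4\pi$.
\end{proof}

It follows that $\mk$ acts compactly on absolutely summable power series. Hence $T:X\to X$ is analytic, maps bounded sets to relatively compact sets, and satisfies
\begin{equation}\label{eqBound}
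T(u)\in\ma\quad\text{and}\quad\|T(u)\|\leq\rho\qquad\text{for all }u\in\ma.
\end{equation}
If $u\in\ma$ and $e^u=\sum a_ks^k$, the equation $T(u)=u$ reads
\begin{equation}\label{eqCoefficients}
d_j=\frac{\lambda\alpha_j}{\int e^u}\sum_{k}a_k\mu_k\beta_{k-1-j},\qquad j\geq0.
\end{equation}
Thus the $d_j$ are linear moments of $f_u$, and $d_0>d_1\geq d_2\geq\dots$. Also $u'(1)<\infty$, since $k\mu_k$ is bounded.

\begin{proposition}\label{propCone}
The prolate critical points with axis $n$ are precisely the densities $f_u$, where $u$ is a non-zero fixed point of $T$ in $\ma$.
\end{proposition}
\begin{proof}
Such a fixed point clearly gives a prolate critical point. Conversely, let $f=f_u$ be a prolate critical point with $u(0)=0$. Being smooth on the sphere, even and axially symmetric, $u$ is a smooth function of $s\in[0,1]$ by Whitney's theorem on even functions. Let $Y,\tilde Y$ be independent and distributed as in \eqref{eqBeta}, and let $W_s=\tilde Y(1-Y+Ys)$. By Lemma \ref{lemmaKernel}, $(\mk F)'(s)=\frac12\mathbb{E}[\tilde YF'(W_s)]$ for polynomials $F$, and hence for all $F\in C^1[0,1]$. Differentiating,
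\begin{equation}\label{eqDerivatives}
u^{(k)}(s)=\frac\lambda2\,\mathbb{E}\left[\tilde Y(Y\tilde Y)^{k-1}f^{(k)}(W_s)\right],\qquad k\geq1.
\end{equation}
The law of $W_s$ has support $[0,1]$, so the case $k=1$ shows that $u'>0$ on $[0,1]$. Let $k\geq2$ and assume that $u',\dots,u^{(k-1)}\geq0$. Then $f^{(k)}\geq fu^{(k)}$. If $\min(u^{(k)}/u')=-M<0$, then for all $s$
\begin{equation}
u^{(k)}(s)\geq-M\frac\lambda2\,\mathbb{E}\left[\tilde Y(Y\tilde Y)^{k-1}f'(W_s)\right]>-Mu'(s),
\end{equation}
which is a contradiction. So all derivatives of $u$ are non-negative, and $u\in\ma$ by Bernstein's theorem on absolutely monotone functions.
\end{proof}

\begin{lemma}\label{lemmaOrder}
If $u,v\in\ma$, then $T'(u)v=\lambda\mk\big(f_u(v-\av v_u)\big)$ belongs to $\ma$. In particular, $u\succeq v\succeq0$ implies that $T(u)\succeq T(v)$.
\end{lemma}
\begin{proof}
It is enough to take $v=s^m$. Consider the probability densities $g_k=(2k+1)s^k$. The coefficient of $s^j$ in $(\mk g_k)'$ is $\alpha_j\alpha_{k+1}\beta_{k-1-j}$. This is non-decreasing in $k$, because for $k>j$ the ratio of consecutive terms is at least $\frac{2k+3}{2k+4}\cdot\frac{2k+1}{2k}>1$. Now $f_u=\sum\pi_kg_k$ for a probability vector $\pi$, and $f_us^m/\av{s^m}_u=\sum\tilde\pi_kg_{k+m}$, where $\tilde\pi_k$ is proportional to $\frac{2k+1}{2k+2m+1}\pi_k$. Both the reweighting by an increasing factor and the shift by $m$ raise the mean of a non-decreasing sequence. This proves the first claim, and the second follows by integrating along the segment from $v$ to $u$.
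\end{proof}

\section{Weakly ordered states are not minimisers}\label{secWeak}

\begin{definition}
For $u\in C[0,1]$ let
\begin{equation}
D(u)=\int(1+f_u)\ln f_u=\av u_u+\av u_0-2\ln\int e^u,\qquad H(u)=-\int\ln f_u=\ln\int e^u-\av u_0.
\end{equation}
\end{definition}

If $T(u)=u$, integrating \eqref{eqEL} against $f_u-1$ gives
\begin{equation}\label{eqEnergyGap}
\mf(f_u)-\mf(1)=\tfrac12D(u).
\end{equation}
We will bound $D(u)$ from below by its value at a quadratic polynomial with the same $d_0$. First we need to know that $d_0$ controls the higher moments from above.

\begin{lemma}\label{lemmaUpper}
If $u\in\ma$ is a non-zero fixed point of $T$ with $d_0\leq\frac{11}{4}$, then $u(1)<1.3\,d_0$.
\end{lemma}
\begin{proof}
Write $d=d_0>0$ and $r=u(1)/d$, and assume that $r\geq1.3$. Let $e^u=\sum a_ks^k$, so that $a_k\geq d^k/k!$ and $\sum a_k=e^{rd}$. By Lemma \ref{lemmaKernel},
\begin{equation}
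\sum_ka_kq_k(r)=0,\qquad\text{where }q_k(r)=\mu_k(2\beta_k-2-r\beta_{k-1}).
\end{equation}
Here $q_0=0$, and $q_k(2)=2\mu_k(\alpha_k-1)<0$ for $k\geq1$. Hence $r=1.3+0.7\epsilon$ with $0\leq\epsilon<1$, and $q_k(r)=(1-\epsilon)q_k(1.3)+\epsilon q_k(2)$. In Appendix \ref{appUpper} it is checked that $q_k(1.3)\leq\bar q=0.0069$ for all $k$. As $q_1(2)=-\frac18$ and $q_2(2)=-\frac5{64}$, we obtain
\begin{equation}\label{eqUpper}
0\leq(1-\epsilon)\left(\sum_k\frac{d^k}{k!}q_k(1.3)+\bar q\,(e^{rd}-e^d)\right)-\epsilon d\left(\frac18+\frac{5d}{128}\right).
\end{equation}
Since $0.7d\leq2$ and $(1-\epsilon)(e^{2\epsilon}-1)\leq2\epsilon$, we have $(1-\epsilon)(e^{rd}-e^{1.3d})\leq0.7\epsilon d\,e^{1.3d}$. Moreover $0.7\bar qe^{1.3d}\leq\frac18+\frac{5d}{128}$, because this holds at $d=0$ and $d=\frac{11}4$ and the left-hand side is convex. Thus \eqref{eqUpper} implies that
\begin{equation}\label{eqP}
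0\leq P(d)=\sum_{k\geq1}\frac{d^k}{k!}\Big(q_k(1.3)+\bar q\,(1.3^k-1)\Big).
\end{equation}
By Appendix \ref{appUpper}, the coefficients of $P$ are negative for $k=1,2$ and positive for $k\geq3$, and $P(\frac{11}4)<0$. Then $P(d)/d^2$ is increasing, so $P(d)<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lemmaMatch}
For $u$ as in Lemma \ref{lemmaUpper}, there exists $\sigma\in[0,0.3\,d_0]$ with $H(u)=H(d_0s+\sigma s^2)$.
\end{lemma}
\begin{proof}
Write $u=d_0s+w$, so that $w(1)<0.3\,d_0$. The function $H$ is convex, with derivative $H'(u)v=\av v_u-\av v_0$. This is non-negative when $u$ and $v$ are non-decreasing, so $H(d_0s)\leq H(u)$. By the intermediate value theorem it remains to show that $H(u)\leq H(d_0s+w(1)s^2)$. By convexity this follows if $\av{s^2-s^m}_u\geq\av{s^2-s^m}_0$ for all $m\geq3$. Now
\begin{equation}
\frac{\int(s^2-s^m)s^k}{\int(s^2-s^m)}=\frac{5(2m+1)}{(2k+5)(2k+2m+1)}\geq\frac{35}{(2k+5)(2k+7)}=:\frac1{2k+1}+\epsilon_k,
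\end{equation}
so it suffices that $\sum a_k\epsilon_k\geq0$. We have $\epsilon_1=\frac29$, and $\epsilon_k\geq0$ for $k\leq11$. For $k\geq12$ we have $\epsilon_k\geq24(2k+1)^{-2}-(2k+1)^{-1}\geq-\frac1{96}$. Since $e^{1.3d_0}-1\leq13d_0$, it follows that $\sum a_k\epsilon_k\geq\frac29d_0-\frac{13}{96}d_0>0$.
\end{proof}

\begin{lemma}\label{lemmaCompare}
Let $u,v\in C[0,1]$ be strictly increasing with $H(u)=H(v)$. Assume that $u-v$ is non-increasing on $[0,s_0]$ and non-decreasing on $[s_0,1]$ for some $s_0\in[0,1]$. Then $D(u)\geq D(v)$.
\end{lemma}
\begin{proof}
Let $f=f_u$ and $g=f_v$, and assume that $f\neq g$. We have $\int f=\int g$ and $\int\ln f=\int\ln g$, and must show that $\int f\ln f\geq\int g\ln g$. The set $\{f<g\}$ is an interval, and $f-g$ takes both signs.

Suppose that this interval has only one endpoint $s_1$ in $(0,1)$, and let $t_1=f(s_1)=g(s_1)$. The function $\phi(t)=t-t_1\ln t$ decreases below $t_1$ and increases above it. Hence $\phi(f)-\phi(g)$ has one sign and is not identically zero, although its integral vanishes. This is impossible.

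So there are two endpoints $s_1<s_2$ in $(0,1)$. Let $t_i=f(s_i)=g(s_i)$, and choose $a,b$ so that $\phi(t)=t\ln t+at+b\ln t$ satisfies $\phi'(t_1)=\phi'(t_2)=0$. As $t\phi'(t)$ is strictly convex, $\phi$ decreases on $[t_1,t_2]$ and increases on either side of it. On the three intervals determined by $s_1,s_2$ we have respectively $g\leq f\leq t_1$, $t_1\leq f\leq g\leq t_2$ and $t_2\leq g\leq f$. Therefore $\phi(f)\geq\phi(g)$ everywhere, and integration gives the result.
\end{proof}

\begin{lemma}\label{lemmaQuadratic}
If $0<d\leq\frac{11}4$ and $0\leq\sigma\leq0.3\,d$, then $D(ds+\sigma s^2)>0$.
\end{lemma}
\begin{proof}
First we reduce to $d=\frac{11}4$. Fix $v=s+\theta s^2$ with $\theta\geq0$. An integration by parts in $x$ gives $\av v_{tv}-\av v_0=tM(t)$, where
\begin{equation}
M(t)=\av\tau_{tv},\qquad\tau(s)=2s(1-s)(1+2\theta s)\left(\tfrac13+\tfrac\theta5(1+s)\right).
\end{equation}
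It follows that $\frac{d}{dt}D(tv)=t^2M'(t)$. The function $\tau$ is strictly log-concave and vanishes at $0$ and $1$, so $\tau-M(t)$ is positive on an interval $(s_1,s_2)$ and negative outside its closure. If $M'(t)=0$, then
\begin{equation}
M''(t)=\big\langle(\tau-M(t))(v-v(s_1))(v-v(s_2))\big\rangle_{tv}<0.
\end{equation}
Thus $M'$ changes sign at most once, and then from positive to negative. As $D(0)=0$, positivity of $D(tv)$ at $t=\frac{11}4$ implies its positivity for all $t\in(0,\frac{11}4]$.

Now let $u=\frac{11}4s+\sigma s^2$, with $0\leq\sigma\leq\bar\sigma=0.825$. Write $D(\sigma)=D(u)$ and $m_k(\sigma)=\av{s^k}_u$, noting that each $m_k$ is increasing. Differentiating twice,
\begin{equation}
D''(\sigma)=\Cov_u(u,s^2)\big(\varrho(\sigma)-2m_2(\sigma)\big),\qquad\varrho(\sigma)=\frac{\Cov_u(u,s^4)}{\Cov_u(u,s^2)}.
\end{equation}
We claim that $\varrho$ is also non-decreasing. It is the mean of $s^2+t^2$ with respect to the probability density on $\{0<s<t<1\}$ proportional to
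\begin{equation}
h(s,t)=(t-s)^2(s+t)\left(\tfrac{11}4+\sigma(s+t)\right)(st)^{-1/2}e^{u(s)+u(t)}.
\end{equation}
We have $\partial_s\partial_t\ln h\geq2(t-s)^{-2}-2(s+t)^{-2}\geq0$. For such a density the FKG inequality \cite{karlinrinott} states that any two functions which are non-decreasing in both variables have non-negative covariance. Applying it to $s^2+t^2$ and $\partial_\sigma\ln h$ proves the claim.

The values in Appendix \ref{appQuadratic} now give $\varrho(\sigma)-2m_2(\sigma)\leq\varrho(\bar\sigma)-2m_2(0)<0.03$ and
\begin{equation}
0<\Cov_u(u,s^2)\leq\tfrac{11}4\big(m_3(\bar\sigma)-m_1(0)m_2(0)\big)+\bar\sigma\big(m_4(\bar\sigma)-m_2(0)^2\big)<0.66,
\end{equation}
so that $D''<0.02$. They also give $D(0)>0.0037$ and $D(\bar\sigma)>0.0011$. Hence for $t\in[0,1]$,
\begin{equation}
D(t\bar\sigma)\geq0.0037(1-t)+0.0011\,t-0.007\,t(1-t),
\end{equation}
and this quadratic has negative discriminant.
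\end{proof}

\begin{proposition}\label{propWeak}
If $u\in\ma$ is a non-zero fixed point of $T$ with $d_0\leq\frac{11}4$, then $\mf(f_u)>\mf(1)$.
\end{proposition}
\begin{proof}
Let $v=d_0s+\sigma s^2$ be given by Lemma \ref{lemmaMatch}. Then $(u-v)'/s=d_1-2\sigma+d_2s+\dots$ is non-decreasing, so Lemma \ref{lemmaCompare} applies. With Lemma \ref{lemmaQuadratic} this gives $D(u)\geq D(v)>0$, and we conclude by \eqref{eqEnergyGap}.
\end{proof}

\section{Stability and uniqueness of strongly ordered states}\label{secStrong}

We now show that $d_0$ also controls the higher moments from below. If $u\succeq v$, then
\begin{equation}\label{eqShifts}
e^u=\sum_{m\geq0}c_ms^me^v,\qquad\text{with } c_0=1,\quad c_m\geq0,\quad c_1^2\leq2c_2.
\end{equation}
Inequalities for the coefficients of $e^u$ can therefore be checked on shifts of the coefficients of $e^v$. For this we include a lemma. A positive sequence $b_0,\dots,b_N$ is called log-concave if $b_{k+1}/b_k$ is non-increasing.

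\begin{lemma}\label{lemmaShift}
Let $b_0,\dots,b_N$ be log-concave. Assume that, for some $k_0\leq N$, we have $\eta_k\leq0$ for $0\leq k<k_0$ and $\eta_k\geq0$ for all $k\geq k_0$. If $\sum_{k\leq N}b_k\eta_k\geq0$, then $\sum_{k\leq N}b_k\eta_{k+m}\geq0$ for all $m\geq0$.
\end{lemma}
\begin{proof}
Put $b_k=0$ for $k<0$. The ratio $t_k=b_{k-m}/b_k$ is non-decreasing for $0\leq k\leq N$. Hence $\sum_{k\leq N}b_k\eta_{k+m}\geq\sum_{k\leq N}t_kb_k\eta_k\geq t_{k_0}\sum_{k\leq N}b_k\eta_k\geq0$.
\end{proof}

\begin{lemma}\label{lemmaLower}
Let $v_0,\dots,v_3\in\ma$ be the polynomials with
\begin{equation}
\begin{split}
v_0'=&\ 2.75,\\
v_1'=&\ 2.75+0.75s+0.27s^2+0.09s^3+0.03s^4,\\
v_2'=&\ 2.75+0.87s+0.39s^2+0.18s^3+0.08s^4+0.04s^5,\\
v_3'=&\ 2.75+0.908s+0.429s^2+0.215s^3+0.109s^4+0.055s^5+0.027s^6+0.013s^7.
\end{split}
\end{equation}
If $u\in\ma$ is a fixed point of $T$ with $d_0\geq\frac{11}4$, then $u\succeq v_3$.
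\end{lemma}
\begin{proof}
By assumption $u\succeq v_0$. Suppose that $u\succeq v_i$ for some $i\leq2$. Write $e^u=\sum a_ks^k$ and $e^{v_i}=\sum b_ks^k$, and set
\begin{equation}\label{eqB}
B_j=\sum_{k\leq12}b_k\mu_k\beta_{k-1-j}.
\end{equation}
For fixed $j$ let $\eta_k=\mu_k(B_0\beta_{k-1-j}-B_j\beta_{k-1})$, so that $\sum_{k\leq12}b_k\eta_k=0$. Since $\beta_{k-1-j}/\beta_{k-1}$ is non-decreasing in $k\geq1$, the $\eta_k$ have the signs required in Lemma \ref{lemmaShift} with $N=12$. The sequence $b_0,\dots,b_{12}$ is log-concave by Appendix \ref{appLower}. The lemma and \eqref{eqShifts} give $\sum a_k\eta_k\geq0$, and so by \eqref{eqCoefficients}
\begin{equation}
d_j\geq\frac{11}{4}\,\frac{\alpha_jB_j}{B_0}.
\end{equation}
With the values of $B_j$ in Appendix \ref{appLower}, this shows that $u\succeq v_{i+1}$.
\end{proof}

To study the linearisation we test it with $(s-1)u'$. This is the variation produced by dilating $u$ in the variable $\sqrt{1-s}$, the distance from the axis. Although the dilation is not a symmetry, its commutator with $\mk$ is explicit and positive. For $F=\sum F_ks^k$ define
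\begin{equation}
G[F]=\sum_{k\geq1}F_k\mu_kR_k,\qquad N[F]=\sum_{k\geq2}\frac{3k}{2k-1}F_k\mu_kR_{k-1},\qquad\Omega[F]=\sum_{k\geq1}\frac{2k}{2k-1}\,\frac{F_k}{2k+1}.
\end{equation}
Here $G[F]=(\mk F)'$ and $N[F]$ are functions of $s$, and $\Omega[F]=\int(1-s)F'$ is a number.

\begin{lemma}\label{lemmaCommutator}
Let $u\in\ma$ be a non-zero fixed point of $T$, and $y=d_0+(s-1)u'$. Then $y\in\ma\setminus\{0\}$, and
\begin{equation}\label{eqCommutator}
\big(y-T'(u)y\big)'=\lambda\big(N[f_u]-\Omega[f_u]\,G[f_u]\big).
\end{equation}
\end{lemma}
\begin{proof}
The coefficients of $y$ are $d_{k-1}-d_k\geq0$, and they sum to $d_0$. Write $f=f_u$. Since $fu'=f'$, we have $T'(u)y=\lambda\mk((s-1)f')+\lambda\Omega[f]\mk f$, while $y=d_0+\lambda(s-1)G[f]$. It remains to show that $((s-1)G[F])'-G[(s-1)F']=N[F]$ for $F=f$. As $f'(1)<\infty$, it is enough to take $F=s^k$. By \eqref{eqBeta}, $((s-1)R_k)'=k(R_k-R_{k-1})$. The left-hand side is therefore
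\begin{equation}
k\mu_k(R_k-R_{k-1})-k(\mu_kR_k-\mu_{k-1}R_{k-1})=k(\mu_{k-1}-\mu_k)R_{k-1}=\frac{3k}{2k-1}\mu_kR_{k-1}.\qedhere
\end{equation}
\end{proof}

The next lemma estimates the terms in \eqref{eqCommutator} on the shifts of $e^{v_3}$. Let $Z_m=\int s^me^{v_3}$, and let $h_m=s^me^{v_3}/Z_m$.

\begin{lemma}\label{lemmaShiftEstimates}
On $[0,1]$ we have $N[h_0]\geq1.118\,G[h_0]$, and $N[h_m]\geq1.237\,G[h_m]$ for $m\geq1$. Furthermore $\Omega[h_0]\leq1.101$, $\Omega[h_1]\leq1.251$, and $\Omega[h_m]\leq1.132$ for $m\geq2$.
\end{lemma}
\begin{proof}
Write $e^{v_3}=\sum b_ks^k$, and let $E=\sum_{k\leq14}b_ks^k$. Since $R_k/k$ is non-increasing, for $k\geq15$ we have $N[s^k]\geq\frac{3(k-1)}{2k-1}G[s^k]\geq1.4\,G[s^k]$, and also $\Omega[s^k]\leq1.1\int s^k$. It is therefore enough to prove the inequalities with $h_m$ replaced by $s^mE/\int s^mE$.

The bounds on $\Omega$ for $m=0,1,2$ are read off from Appendix \ref{appStability}. For $m\geq1$ we have $\Omega[s^mE]=\frac12\int s^mE+\frac12\int s^{m-1}E$. By the Cauchy-Schwarz inequality $\Omega[s^mE]/\int s^mE$ is then non-increasing in $m\geq1$, which gives the remaining bounds.

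Let $F=s^mE$, and let $\vartheta=1.118$ if $m=0$ and $\vartheta=1.237$ otherwise. At $s=1$,
\begin{equation}\label{eqAtOne}
N[F](1)-\vartheta G[F](1)=\sum_{k\geq1}F_k\,k\mu_k\left(\frac{3(k-1)}{2k-1}-\vartheta\right)\geq0.
\end{equation}
For $m=0,1$ this is read off from Appendix \ref{appStability}, and for $m\geq2$ it follows from the case $m=1$ by Lemma \ref{lemmaShift}. For general $s$, write
\begin{equation}
N[F]-\vartheta G[F]=\sum_{k\geq1}\chi_k\frac{R_k(s)}{k},\qquad\chi_k=k\mu_k\left(\frac{3(k+1)}{2(k+2)}F_{k+1}-\vartheta F_k\right).
\end{equation}
By Appendix \ref{appStability}, $\frac{i+1}{i+2}\,\frac{b_{i+1}}{b_i}$ is decreasing for $0\leq i\leq13$. The same is then true of $\frac{i+m+1}{i+m+2}\,\frac{b_{i+1}}{b_i}$, which differs from it by the factor $1+\frac{m}{(i+1)(i+m+2)}$. Hence there is $k_0\geq1$ such that $\chi_k\geq0$ for $k<k_0$ and $\chi_k\leq0$ for $k\geq k_0$. As $R_k/k$ is non-increasing, $N[F]-\vartheta G[F]\geq k_0^{-1}R_{k_0}\sum\chi_k$, and $\sum\chi_k$ is the non-negative quantity in \eqref{eqAtOne}.
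\end{proof}

\begin{proposition}\label{propStable}
If $u\in\ma$ is a fixed point of $T$ with $d_0\geq\frac{11}4$, then the spectral radius of $T'(u)$ on $X$ is less than $1$.
\end{proposition}
\begin{proof}
By Lemma \ref{lemmaLower} and \eqref{eqShifts}, $f_u=\sum\pi_mh_m$, where $\pi$ is the probability vector proportional to $(c_mZ_m)$. We have $\pi_0>0$, and $\pi_1^2\leq2\pi_0\pi_2$ because $Z_1^2\leq Z_0Z_2$. By Lemma \ref{lemmaOrder}, $G[h_m]\geq G[h_0]>0$, and so $G[f_u]\geq G[h_0]$. Lemma \ref{lemmaShiftEstimates} now gives
\begin{equation}
N[f_u]\geq1.237\,G[f_u]-0.119\,\pi_0G[h_0]\geq(1.237-0.119\,\pi_0)\,G[f_u],
\end{equation}
and therefore
\begin{equation}
\frac{N[f_u]}{G[f_u]}-\Omega[f_u]\geq0.017\,\pi_0-0.014\,\pi_1+0.105\,\pi_2>0.
\end{equation}
The last inequality holds because $\pi_1\leq\frac12\pi_0+\pi_2$. By Lemma \ref{lemmaCommutator}, both $y$ and $z=y-T'(u)y$ are strictly increasing.

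The operator $T'(u)$ is compact and preserves the closed cone $\ma$, which spans $X$. If its spectral radius $\Lambda$ is positive, the Krein-Rutman theorem gives $v\in\ma\setminus\{0\}$ with $T'(u)v=\Lambda v$. As the kernel is symmetric, $\Cov_u(v,T'(u)y)=\Cov_u(T'(u)v,y)$. Hence
\begin{equation}
(1-\Lambda)\Cov_u(v,y)=\Cov_u(v,z).
\end{equation}
Both covariances are positive, since $v$, $y$ and $z$ are strictly increasing. Thus $\Lambda<1$.
\end{proof}

\begin{proposition}\label{propUnique}
For each $\rho>0$, $T$ has at most one fixed point in $\ma$ with $d_0\geq\frac{11}4$.
\end{proposition}
\begin{proof}
Given such a fixed point $u$, let $C(u)=\{v\succeq u:\|v\|\leq\rho\}$. This set is closed, bounded and convex, and $T$ maps it compactly into itself by \eqref{eqBound} and Lemma \ref{lemmaOrder}. We use the fixed point index relative to $C(u)$, which is additive, is invariant under compact homotopies, and equals $1$ for constant maps \cite[Section 11]{amann}. In particular the index of $T$ on all of $C(u)$ is $1$.

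Proposition \ref{propStable} applies to every fixed point $w\in C(u)$, so $T$ is a contraction near $w$ in an equivalent norm. Therefore $w$ is isolated, and the homotopy $(1-t)w+tT$ shows that its index is $1$. The set of fixed points is compact, hence finite, and by additivity it consists of $u$ alone.

Now let $u_1,u_2$ be fixed points as in the statement. The set $C(u_1)\cap C(u_2)$ contains $T(u_1+u_2)$ and is invariant under $T$, so it contains a fixed point by Schauder's theorem. This must equal both $u_1$ and $u_2$.
\end{proof}

\section{The phase diagram}\label{secPhase}

\begin{theorem}\label{theoremMain}
There exist $\rho_c\in(0,\frac{32}\pi]$ and a real-analytic curve $\rho\mapsto u_\rho\in\ma\setminus\{0\}$, defined for $\rho\geq\rho_c$, such that the following hold with $f_\rho=f_{u_\rho}$.
\begin{enumerate}
\item If $\rho<\rho_c$, the isotropic state is the only minimiser of $\mf(\cdot,\rho)$.
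\item If $\rho>\rho_c$, the minimisers are precisely the densities $p\mapsto f_\rho((p\cdot n)^2)$, $n\in\Sp$.
\item If $\rho=\rho_c$, the minimisers are precisely these densities and the isotropic state.
\end{enumerate}
The order parameter $S(\rho)=\frac12\av{3s-1}_{u_\rho}$ has positive derivative, and $S(\rho_c)>0.49$.
\end{theorem}
\begin{proof}
By Propositions \ref{propProlate}, \ref{propCone} and \ref{propWeak}, a non-constant minimiser is, after a rotation, of the form $f_u$, where $u\in\ma$ is a fixed point with $d_0>\frac{11}4$. By Proposition \ref{propUnique} there is at most one such $u$ for each $\rho$, and by \eqref{eqBound} there is none if $\rho\leq\frac{11}4$.

Let $\rho_c$ be the infimum of those $\rho$ for which the isotropic state is not a minimiser. Then $\rho_c>0$. Since $\mk s=\frac s8$, the second variation at the isotropic state in the direction $s-\frac13$ is negative when $\lambda>8$, so $\rho_c\leq\frac{32}\pi$. For non-constant $f$ of finite entropy, $\mf(f,\rho)-\mf(1,\rho)$ is an affine function of $\rho$ that is positive at $\rho=0$. It follows that the isotropic state is the only minimiser for $\rho<\rho_c$, is a minimiser at $\rho_c$, and is not a minimiser for $\rho>\rho_c$. This proves (1) and (2), and defines $u_\rho$ for $\rho>\rho_c$.

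For bounded $\rho$, the fixed points in $\ma$ lie in a compact subset of $X$. Hence as $\rho\searrow\rho_c$ a subsequence of $u_\rho$ converges to a fixed point $u_{\rho_c}$ with $d_0\geq\frac{11}4$. The corresponding density is a minimiser by continuity of the energy, which proves (3).

Compactness and Proposition \ref{propUnique} show that $u_\rho$ is continuous on $[\rho_c,\infty)$. It is analytic by Proposition \ref{propStable} and the implicit function theorem. Moreover
\begin{equation}
\rho\,\partial_\rho u_\rho=\sum_{k\geq0}T'(u_\rho)^ku_\rho\in\ma\setminus\{0\},
\end{equation}
so that $S'(\rho)=\frac32\Cov_{u_\rho}(s,\partial_\rho u_\rho)>0$. Finally, $u_{\rho_c}\succeq v_3$ gives $\av s_{u_{\rho_c}}\geq\av s_{v_3}\geq\int sE/\int E>0.666$, by Appendix \ref{appStability}.
\end{proof}

At slightly higher concentrations the minimality assumption can be dropped.

\begin{corollary}
If $\rho\geq11$, then up to rotation $f_\rho$ is the only prolate solution of Onsager's equation \eqref{eqEL}.
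\end{corollary}
\begin{proof}
Let $u\in\ma$ be a non-zero fixed point, and $d=d_0$. Then $u\succeq T(ds)$ by Lemma \ref{lemmaOrder}. As $\lambda>8.6$, comparing the coefficients of $s$ gives
\begin{equation}
0\geq8.6\sum_{k\geq1}\frac{d^k}{k!}\mu_k\beta_{k-1}-d\int e^{ds}=\sum_{k\geq1}\frac{d^k}{k!}\left(\frac{8.6\,k\alpha_k^2}{k+1}-\frac{k}{2k-1}\right).
\end{equation}
The coefficients are positive for $k\leq3$ and negative for $k\geq4$. At $d=\frac{11}4$ the sum exceeds $8.6\times1.199-2.75\times3.621>0$, by Appendices \ref{appQuadratic} and \ref{appLower}. It is then positive on all of $(0,\frac{11}4]$. Hence $d>\frac{11}4$, and Proposition \ref{propUnique} applies.
\end{proof}

\begin{remark}
In summary, the minimum of \eqref{eqEnergy} is an analytic function of $\rho$ except at the single point $\rho_c$, where the transition is discontinuous. There is no biaxial minimiser and no transition between nematic minimisers. These statements concern homogeneous states at fixed concentration. We have not counted the metastable and unstable solutions with $d_0<\frac{11}4$, nor studied the convex envelope of the free-energy density in $\rho$, which determines the concentrations at which phases coexist.
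\end{remark}

\appendix

\section{The explicit sums}
If $v(0)=0$ and $v'=\sum\delta_js^j$, the coefficients of $e^v=\sum b_ks^k$ are given by
\begin{equation}\label{eqRecursion}
b_0=1,\qquad kb_k=\sum_{j=0}^{k-1}\delta_jb_{k-1-j}.
\end{equation}
All the values below follow from this recursion and the definitions. Each is accurate to one unit in the last place shown. Those in Appendices \ref{appLower} and \ref{appStability} are rational numbers given by finite sums.

\subsection{The values for Lemma \ref{lemmaUpper}}\label{appUpper}
We have $q_k(1.3)=\mu_k((1.4k+2)\alpha_k-2)$, and the first values are as follows.
\begin{center}\small
\begin{tabular}{c|ccccccccccc}
$k$&1&2&3&4&5&6&7&8&9&10&11\\\hline
$10^3q_k(1.3)$&$-37.5$&$-12.5$&$-2.441$&2.136&4.406&5.577&6.177&6.461&6.564&6.561&6.493
\end{tabular}
\end{center}
Since $(1.4k+2)\alpha_k$ is increasing for $k\geq1$, all later values are positive. For $k\geq12$, Wallis' inequalities give $(1.4k+2)\alpha_k^2\leq0.489$ and $2\alpha_k\geq1.128\,t$, where $t=(k+1)^{-1/2}$. Hence
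\begin{equation}
q_k(1.3)\leq\frac{t^2}{2}(0.489-1.128\,t)\leq\frac{2\,(0.489)^3}{27\,(1.128)^2}<0.0069.
\end{equation}
The signs of the coefficients in \eqref{eqP} follow from the table. At $d=\frac{11}4$ we have $\sum\frac{d^k}{k!}q_k(1.3)=-0.1424$, where the terms with $k\geq12$ contribute less than $10^{-5}$. Also $\bar q\,(e^{1.3d}-e^d)=0.1384$. Thus $P(\frac{11}4)<-0.003$.

\subsection{The values for Lemma \ref{lemmaQuadratic}}\label{appQuadratic}
For $u=\frac{11}4s+\sigma s^2$ and $e^u=\sum b_ks^k$, we have $\int s^je^u=\sum_kb_k/(2k+2j+1)$. The remainders are controlled by $\sum b_k=e^{u(1)}$, and the terms with $k\geq22$ contribute less than $10^{-6}$.
\begin{center}\small
\begin{tabular}{c|cccccccc}
$\sigma$&$\int e^u$&$m_1$&$m_2$&$m_3$&$m_4$&$m_5$&$m_6$&$D$\\\hline
0&3.62044&0.60375&0.45625&&&&&0.00380\\
0.825&5.46713&0.67982&0.54240&0.45645&0.39590&0.3504&0.3147&0.00115
\end{tabular}
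\end{center}
At $\sigma=0.825$ we have $\Cov_u(u,s^2)=0.3251$ and $\Cov_u(u,s^4)=0.3059$, so that $\varrho(\bar\sigma)<0.942$.

\subsection{The values for Lemma \ref{lemmaLower}}\label{appLower}
For $v_0$ we have $b_k=2.75^k/k!$. In all cases $b_0=1$ and $b_1=2.75$. The remaining coefficients are listed below, and all four sequences are log-concave.
\begin{center}\small
\begin{tabular}{c|ccccccc}
$k$&2&3&4&5&6&7&8\\\hline
$v_1$&4.1563&4.5874&4.1413&3.2457&2.2878&1.4831&0.8976\\
$v_2$&4.2163&4.7924&4.5249&3.7665&2.8637&2.0324&1.3645\\
$v_3$&4.2353&4.8576&4.6497&3.9429&3.0690&2.2427&1.5619
\end{tabular}

\medskip
\begin{tabular}{c|cccccc}
$k$&9&10&11&12&13&14\\\hline
$v_1$&0.5128&0.2787&0.1450&0.0726&&\\
$v_2$&0.8743&0.5382&0.3199&0.1843&&\\
$v_3$&1.0467&0.6790&0.4282&0.2633&0.1582&0.0932
\end{tabular}
\end{center}
The sums \eqref{eqB} take the following values.
\begin{center}\small
\begin{tabular}{c|cccccccc}
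&$B_0$&$B_1$&$B_2$&$B_3$&$B_4$&$B_5$&$B_6$&$B_7$\\\hline
$v_0$&1.1999&0.6561&0.3156&0.1334&0.0499&&&\\
$v_1$&1.6976&1.0861&0.6547&0.3729&0.2018&0.1043&&\\
$v_2$&1.8555&1.2265&0.7732&0.4664&0.2707&0.1517&0.0822&0.0428
\end{tabular}
\end{center}
In the row of $v_i$, the number $\frac{11}{4}\alpha_jB_j/B_0$ is at least the coefficient of $s^j$ in $v_{i+1}'$.

\subsection{The values for Lemma \ref{lemmaShiftEstimates}}\label{appStability}
For the coefficients of $e^{v_3}$, the ratios $\frac{i+1}{i+2}\,\frac{b_{i+1}}{b_i}$, $0\leq i\leq13$, are
\begin{center}\small
1.375, 1.027, 0.860, 0.766, 0.707, 0.667, 0.639, 0.619, 0.603, 0.590, 0.578, 0.568, 0.558, 0.550.
\end{center}
With $E=\sum_{k\leq14}b_ks^k$, the remaining sums are as follows.
\begin{center}\small
\begin{tabular}{c|cccc|cc}
$F$&$G[F](1)$&$N[F](1)$&$\int F$&$\Omega[F]$&$N[F](1)/G[F](1)$&$\Omega[F]/\int F$\\\hline
$E$&3.2061&3.5871&4.9359&5.4330&1.1189&1.1007\\
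$sE$&3.1660&3.9174&3.2875&4.1117&1.2373&1.2507\\
$s^2E$&&&2.6041&2.9458&&1.1312
\end{tabular}
\end{center}

\end{document}
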